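\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\tr{\mathrm{tr}}
\def\dist{\mathrm{dist}}
\def\tail{\mathrm{tail}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bN{\mathbb{N}}
\def\bT{\mathbb{T}}
\def\bE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\OL{\mathcal{O}(L^{-\infty})}

\title{Stability of topological order \\ under Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider charged particles on a $d$-dimensional periodic lattice, in a gapped and topologically ordered phase. We add a weak, unscreened repulsion $|x|^{-s}$ with $d-2<s<d$. This range contains the Coulomb potential in a planar sample, and the interaction is not summable anywhere in it. We prove that the gap stays open uniformly in the volume, that the ground states remain locally indistinguishable, and that their splitting vanishes faster than any power of the size of the system. The endpoint $s=d-2$, which is the Coulomb potential in three dimensions, is not covered.
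\end{abstract}

\section{Introduction}

Charged particles on a lattice $\Lambda$ of linear size $L$, in a neutralizing background, have a Hamilton operator of the form
\begin{equation}\label{eq:H}
H = H_0+\Phi+\lambda V, \qquad V=\frac12\sum_{x\neq y} v_L(x-y)\,(n_x-\nu)(n_y-\nu)\,.
\end{equation}
Here $n_x$ is the charge at the site $x$, $H_0$ has finite range, $\Phi$ is a small perturbation of finite range and $v_L(x)\simeq|x|^{-s}$. The main physical example is a planar sample with Coulomb repulsion, that is $d=2$, $s=1$ and $\lambda>0$.

We are interested in the case where $H_0$ is topologically ordered \cite{WN,K}. On a torus it then has several ground states, separated by a gap from the rest of the spectrum, and no local measurement can tell them apart. To describe a phase of matter, these properties must survive perturbations. Bravyi, Hastings and Michalakis \cite{BHM,BH} proved that they do if $H_0$ is a sum of commuting projections. Michalakis and Zwolak \cite{MZ} extended the theorem to frustration-free Hamiltonians (see also \cite{NSY}, and \cite{X} for a recent application to dimer models). For gapped free fermions, stability results were obtained in \cite{GMP,Has,DS}. In all these works, the perturbation is required to decay sufficiently fast.

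Less is known about slowly decaying interactions. Lapa and Levin \cite{LL} showed that the gap and the degeneracy of certain Hamiltonians with a broken Ising symmetry are stable under summable interactions, which for a power law means $s>d$. Locality properties of ground states with long-range interactions are studied in \cite{WH,TW,CMS}. For example, the automorphic equivalence of \cite{TW} holds for $s>3d+1$, with the gap as an assumption. Olgiati and Rougerie \cite{OR} consider long-range perturbations of the Laughlin phase, but they work from the start in the space of Laughlin-type wave functions and do not address the gap. We know of no stability theorem for topological order that allows $s<d$. In particular, it has remained open whether topological order is compatible with an unscreened Coulomb interaction.

There are two difficulties when $s<d$. First, the norm of $V$ is of order $L^{2d-s}$, which exceeds the volume. For any $\lambda<0$, a macroscopic separation of charges therefore overwhelms $H_0$, and a proof has to use the sign of $\lambda$. Second, $V$ couples distant points of the torus directly. Even if the gap persists, one could expect the degeneracy to be lifted by a power of $1/L$. We show that, for $\lambda\ge0$ small and $s>d-2$, the gap persists and no such splitting occurs.

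To state the result, let $\bT=\bR^d/L\bZ^d$, and let $\Lambda\subset\bT$ consist of the integer translates of a fixed finite set. The sites carry either finite-dimensional spins or finitely many fermionic modes. We write $B(z,\ell)$ for the ball in $\bT$ with respect to the maximum norm, and $\cA_X$ for the algebra of observables in $X\subset\bT$ (for fermions, the even ones). The charge $n_x\in\cA_{\{x\}}$ is self-adjoint with integer spectrum, and $\cN=\sum_x n_x$. These data are $\bZ^d$-periodic and independent of $L$. We fix a range $\ell_0\ge2$. A periodic sum $\sum_{x\in\Lambda}q_x$ is called \emph{admissible} if the $q_x\in\cA_{B(x,\ell_0)}$ are self-adjoint, uniformly bounded and commute with $\cN$.

As unperturbed system we take a Hamiltonian $\cH$ with the following three properties, which are of the type used in \cite{MZ}. All constants are independent of $L$.
\begin{itemize}
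\item[(A1)] \emph{No frustration.} $\cH=\sum_{x\in\Lambda}h_x$, with $0\le h_x\in\cA_{B(x,\ell_0)}$, has a non-trivial kernel. We denote by $Q$ the projection onto it, and we set $D=\tr\,Q$ and $\omega(O)=D^{-1}\tr\,QO$.
\item[(A2)] \emph{Local gap.} For a ball $B$, let $\cH_B$ be the sum of the $h_x$ with $B(x,\ell_0)\subset B$, and let $Q_B$ project onto its kernel. There is $\gamma>0$ such that $\cH_B\ge\gamma(1-Q_B)$ for all balls, including $B=\bT$.
\item[(A3)] \emph{Local topological order.} For all $p\in\bN$, $1\le\ell\le L/8$ and $O\in\cA_{B(z,\ell)}$,
\[ \big\|Q_{B(z,2\ell)}\,O\,Q_{B(z,2\ell)}-\omega(O)\,Q_{B(z,2\ell)}\big\|\le C_p\,\ell^{-p}\|O\|\,. \]
\end{itemize}
The background is fixed by neutrality, $\nu=\omega(\cN)/|\Lambda|$. On the torus we use the Ewald potential
\begin{equation}\label{eq:ewald}
v_L(x)=\frac{1}{L^s}+\frac{c_{d,s}}{L^d}\sum_{k\in(2\pi/L)\bZ^d\setminus\{0\}}\frac{e^{ik\cdot x}}{|k|^{d-s}}\,,
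\end{equation}
where $c_{d,s}|k|^{s-d}$ is the Fourier transform of $|x|^{-s}$. The series converges as a distribution, and $v_L(x)=|x|^{-s}+\mathcal O(L^{-s})$ on $[-L/2,L/2]^d$. The constant term gives a charging energy to non-neutral states, so that we need not fix the total charge.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $d-2<s<d$. Assume that $H_0=\cH$ is admissible and satisfies (A1)--(A3). Then there exist $\eps,L_0>0$ such that the following holds for all $L\ge L_0$, all $0\le\lambda\le\eps$ and all admissible $\Phi=\sum_x\phi_x$ with $\|\phi_x\|\le\eps$.

Let $E_1\le E_2\le\dots$ be the eigenvalues of (\ref{eq:H}), counted with multiplicity. Then
\begin{equation}\label{eq:gap} E_{D+1}-E_D\ge\gamma/2 \end{equation}
and, for every $p\in\bN$,
\begin{equation}\label{eq:split} E_D-E_1\le C_p\,L^{-p}\,. \end{equation}
Moreover, let $\Pi$ be the spectral projection for $E_1,\dots,E_D$. If $\kappa<1$ and $O\in\cA_{B(z,L^\kappa)}$, then
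\begin{equation}\label{eq:tqo}
\big\|\Pi O\Pi-D^{-1}(\tr\,\Pi O)\,\Pi\big\|\le C_{p,\kappa}\,L^{-p}\|O\|\,.
\end{equation}
\end{theorem}

The degeneracy $D$ may depend on $L$, and the constants do not depend on it. In two dimensions, the theorem covers all exponents $0<s<2$. In three dimensions it covers $1<s<3$, and thus misses the Coulomb potential. There, our bounds for the contributions of the different length scales are no longer summable.

Here is an example with fractionally charged excitations, a finite-dimensional variant of the models of \cite{SM,LBKS}. On the square lattice, place charges $n_v\in\{0,1,2\}$ on the vertices and $n_e\in\{0,1\}$ on the midpoints of the edges. Let $\pi_v$ project onto the constraint $2n_v+\sum_{e\ni v}n_e=4$. For a face $f$, let $F_f$ replace $n_e$ by $1-n_e$ on its four edges and readjust the charges at its corners so as to keep their constraints. We set $F_f=0$ if one of these four constraints is violated. The operator
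\[ H_0=\sum_v(1-\pi_v)+\sum_f\Big(1-\frac{F_f+F_f^2}{2}\Big) \]
is an admissible sum of commuting projections. The local change of variables $n_v\to n_v+\lfloor\frac12\sum_{e\ni v}n_e\rfloor$ modulo $3$ turns its ground state conditions into those of the toric code, together with $n_v=2$. Hence (A1)--(A3) hold with $D=4$ and $\gamma=1$ (see \cite{BHM} for the toric code). Since $2\cN=\sum_v(2n_v+\sum_{e\ni v}n_e)$, a constraint violated by one unit carries the charge $\pm1/2$. By Theorem \ref{thm:main}, the fourfold degeneracy survives weak hopping together with a weak Coulomb repulsion.

The proof starts from an idea of Porta, Rademacher, Saffirio and Schlein \cite{PRSS}. In their work on the Hartree-Fock dynamics, they use a smooth Fefferman-de la Llave representation \cite{FDL} to write the Coulomb interaction in terms of densities smeared over all positions $z$ and scales $r$. They then bound each smeared density through a commutator, which only sees the gradient of the smearing function. They do this to control the singularity at short distances; we do it at large distances. The scale $r$ contributes a sum of squares $A_{r,z}^2$. These have large norm, but charge conservation and a commutator bound show that they are of order $r^{d-2-s}$ on the ground states of a gapped system. We split each square into a term of small norm and a positive term that annihilates the ground states (Lemma \ref{lm:split}). We then switch on the scales in increasing order, and the losses in the gap are summable if $s>d-2$.

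We also use the quasi-adiabatic continuation of \cite{HW,BMNS}, and we convert it into a relative bound as in \cite{BH,MZ}. Our propagation estimate follows \cite{LR}. Basing such an estimate on the commutators of the terms in the Hamiltonian, rather than on their norms, is an idea that appears in \cite{PHKM}.

\section{Multiscale Representation}

Throughout, $C$, $C_p$, \dots\ denote constants that do not depend on $L$, on the coupling $\eps\le1$, on positions or on scales. We write $\OL$ for a number or an operator bounded by $C_pL^{-p}$ for every $p$.

For $O\in\cA_\bT$, we define
\[ \tail_z(O,\ell)=\sup\big\{\|[O,T]\| : \|T\|\le1,\ T\text{ supported outside }B(z,\ell)\big\}\,, \]
where, for fermions, $T$ may also be odd. Let $\bE_{z,\ell}O$ be the average of $TOT^*$ over the unitaries $T$ supported outside $B(z,\ell)$. The map $\bE_{z,\ell}$ is a contraction onto $\cA_{B(z,\ell)}$, it preserves self-adjointness, and
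\[ \|O-\bE_{z,\ell}O\|\le\tail_z(O,\ell)\,. \]
We say that $O$ is \emph{localized at $(z,\xi)$ with size $a$} if
\[ \|O\|\le Ca,\qquad \tail_z(O,\ell)\le C_p\,a\,(\xi/\ell)^p\quad\text{for all }\ell\ge\xi,\ p\in\bN\,. \]
A product of such operators is again localized, and the sizes multiply. A unitary is \emph{locally generated} if it is the time-one propagator of $\int_\bT dz\,D_z(t)$, where the $D_z(t)$ are self-adjoint, piecewise continuous in $t$, and localized at $(z,1)$ with size $1$.

We will prove a more general version of Theorem \ref{thm:main}, in which $H_0$ itself may be frustrated.

\begin{theorem}\label{thm:gen}
Let $d\ge2$ and $d-2<s<d$, and let $H_0$ be admissible. Suppose that there are a Hamiltonian $\cH$ satisfying (A1)--(A3) and a locally generated unitary $\cU_0$ such that $K_0=\cU_0^*H_0\,\cU_0$ obeys
\begin{equation}\label{eq:hyp}
[K_0,Q]=0,\qquad K_0Q=\OL,\qquad K_0\ge\cH-\OL\,.
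\end{equation}
Set $\nu=\omega(\cU_0^*\cN\cU_0)/|\Lambda|$. Then the conclusions of Theorem \ref{thm:main} hold.
\end{theorem}

Theorem \ref{thm:main} is the case $\cU_0=1$, $H_0=\cH$. Notice that $\cH$ and $\cU_0$ need not conserve the charge, and that some degrees of freedom may be neutral. Before checking (\ref{eq:hyp}), one may therefore add a decoupled neutral layer of opposite chirality, in the spirit of \cite{Has}. We do not, however, verify (\ref{eq:hyp}) for a fractional quantum Hall Hamiltonian.

We turn to the decomposition of $V$. Let $\chi\ge0$ be smooth, radial and supported in the unit ball. Set $g=\chi*\chi$ and $\chi_{r,z}(x)=r^{-s/2}\chi((x-z)/r)$. By scaling, we can normalize $\chi$ so that
\begin{equation}\label{eq:FdL}
\frac{1}{2|x-y|^s}=\int_0^\infty\frac{dr}{r^{1+s}}\,g\Big(\frac{x-y}{r}\Big)=\int_0^\infty\frac{dr}{r}\int\frac{dz}{r^d}\,\chi_{r,z}(x)\chi_{r,z}(y)\,.
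\end{equation}
We fix $\eta=s+2-d\in(0,2)$ and two exponents $\vartheta,\delta$ with
\[ \frac{d}{s+2}<\vartheta<1,\qquad 0<\delta\le\frac{\eta}{4d},\qquad \vartheta(1+\delta)<1\,, \]
and we put $R=L^\vartheta$. Comparing Fourier coefficients in (\ref{eq:ewald}) and (\ref{eq:FdL}), we find for $x\ne0$
\[ \frac12v_L(x)=\int_0^R\frac{dr}{r^{1+s}}\,g(x/r)+\sum_{k\in(2\pi/L)\bZ^d}\mu_k\,e^{ik\cdot x}\,, \]
where $g(\cdot/r)$ is regarded as a function on $\bT$, and
\[ \mu_k=\frac1{L^d}\int_R^\infty dr\,r^{d-s-1}\hat\chi(rk)^2\quad(k\ne0),\qquad \mu_0=\frac1{2L^s}-\frac{\hat\chi(0)^2R^{d-s}}{(d-s)L^d}\,. \]
For large $L$, all $\mu_k$ are non-negative. The rapid decay of $\hat\chi$ gives
\begin{equation}\label{eq:mu}
\sum_k\mu_k\le CR^{-s},\qquad\sum_k\mu_k|k|^2\le CR^{-s-2},\qquad\sum_{|k|\ge1}\mu_k=\OL\,.
\end{equation}
For a real function $f$ on $\Lambda$, let $\rho(f)=\sum_xf(x)(n_x-\nu)$. With $A_{r,z}=\rho(\chi_{r,z})$, we obtain
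\[ V=V_{\rm sr}+\int_1^R\frac{dr}{r}\int_\bT\frac{dz}{r^d}\,A_{r,z}^2+W_\infty\,, \]
where
\[ W_\infty=\sum_k\mu_k\big[\rho(\cos k\cdot x)^2+\rho(\sin k\cdot x)^2\big]\,. \]
The operator $V_{\rm sr}$ collects the scales $r<1$ and subtracts the diagonal terms $x=y$ of the other two contributions. It is admissible.

To switch on the scales one after the other, we set $\sigma_*=1+\log R$ and $r(\sigma)=\max(1,e^{\sigma-1})$. For $0\le\sigma\le\sigma_*$, we define
\[ H_\sigma=H_0+\min(\sigma,1)(\Phi+\lambda V_{\rm sr})+V_\sigma,\qquad V_\sigma=\lambda\int_1^{r(\sigma)}\frac{dr}{r}\int_\bT\frac{dz}{r^d}\,A_{r,z}^2\,. \]
Then $H=H_{\sigma_*}+\lambda W_\infty$. Let $e_\sigma$ be the lowest eigenvalue of $H_\sigma$, let $P_\sigma$ be the projection associated with its $D$ lowest eigenvalues, and let $\omega_\sigma(O)=D^{-1}\tr\,P_\sigma O$. We call $\sigma$ \emph{regular} if, for all $\sigma'\le\sigma$,
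\begin{itemize}
\item[(R1)] the $D$ lowest eigenvalues of $H_{\sigma'}$ are separated from the others by at least $\gamma/2$;
\item[(R2)] they lie in an interval of length $1/L$;
\item[(R3)] $\|P_{\sigma'}n_xP_{\sigma'}-\omega_{\sigma'}(n_x)P_{\sigma'}\|\le L^{-2d}$ for all $x\in\Lambda$.
\end{itemize}
If $\sigma$ is regular, then $\omega_\sigma$ is periodic. It is also neutral, $\omega_\sigma(\rho(1))=0$, because $\tr\,P_{\sigma'}\cN$ is an integer that depends continuously on $\sigma'$.

It is useful to sort the terms of $H_\sigma-V_\sigma$ by the charge that they transfer. Taking Fourier coefficients with respect to the unitaries $\exp(i\sum_y\theta_yn_y)$, we write each term $q_x$ as a sum of boundedly many operators $k_b\in\cA_{B(x,\ell_0)}$, with $\|k_b\|\le C$ and $[n_y,k_b]=m_b(y)k_b$. We put $x_b=x$. The functions $m_b$ are uniformly bounded and supported in $B(x_b,\ell_0)$. Charge conservation means that $\sum_ym_b(y)=0$. Hence
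\begin{equation}\label{eq:kb}
H_\sigma=\sum_bk_b+V_\sigma,\qquad F(n)\,k_b=k_b\,F(n+m_b)
\end{equation}
for every function $F$ of the charges $n=(n_x)_{x\in\Lambda}$. The quadratic form
\[ \cE(f)=\sum_b\langle m_b,f\rangle^2 \]
vanishes on constants. More precisely, $|\langle m_b,f\rangle|\le C\sup_{B(x_b,\ell_0)}|\nabla f|$ if $f$ is smooth on $\bT$. The next lemma plays the role of the commutator estimate of \cite{PRSS}.

\begin{lemma}\label{lm:comm}
Let $\sigma$ be regular and $L\ge4/\gamma$. For every real $f$,
\begin{equation}\label{eq:var}
\|\rho(f)P_\sigma\|\le C\big[\cE(f)^{1/2}+|\omega_\sigma(\rho(f))|+L^{-d}\|f\|_\infty\big]\,.
\end{equation}
Next, let $W=\sum_i\rho(f_i)^2$ and $\beta>0$ satisfy $\sum_i\cE(f_i)\le\beta$ and $\|P_\sigma WP_\sigma\|\le\beta$. With $S=(1+W/\beta)^{1/2}$ we have, for all $j\in\bN$ and all vectors $u$,
\begin{equation}\label{eq:agmon}
\|S^jP_\sigma\|\le C_j,\qquad \|S^ju\|\le C_j\big[\|S^j(H_\sigma-e_\sigma)u\|+\|u\|\big]\,.
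\end{equation}
\end{lemma}

\begin{proof}
In this proof we write $\tilde H=H_\sigma-e_\sigma$ and $P=P_\sigma$. For a real function $F$ of the charges, $2F\tilde HF=F^2\tilde H+\tilde HF^2+[F,[\tilde H,F]]$. By (\ref{eq:kb}),
\[ [F,[\tilde H,F]]=-\sum_b\big(F(n)-F(n-m_b)\big)\,k_b\,\big(F(n+m_b)-F(n)\big)\,. \]
Since $\tilde H\ge\frac\gamma2(1-P)$, it follows that
\begin{equation}\label{eq:IMS}
\frac\gamma2\|Fu\|^2\le\frac\gamma2\|PFu\|^2+\|Fu\|\,\|F\tilde Hu\|+C\sum_{b,\pm}\big\|\big(F(n\pm m_b)-F(n)\big)u\big\|^2.
\end{equation}
If $u=Pu$ is normalized, then $\|Fu\|\,\|F\tilde Hu\|\le\|FP\|^2/L$ by (R2). After taking the supremum over such $u$, this term can be absorbed on the left. For $F=\rho(f)$ we obtain $\|FP\|^2\le2\|PFP\|^2+C\cE(f)$, and (\ref{eq:var}) follows from (R3).

Now take $F=S^j$. By the triangle inequality, $|S(n\pm m_b)-S(n)|\le d_b$, where $d_b^2=\beta^{-1}\sum_i\langle m_b,f_i\rangle^2$ satisfies $\sum_bd_b^2\le1$. Since $S\ge1$, the last term in (\ref{eq:IMS}) is at most $C_j\|S^{j-1}u\|^2$. Moreover, $\|PS^ju\|\le\|SP\|\,\|S^{j-1}u\|\le\sqrt2\,\|S^{j-1}u\|$. Both bounds in (\ref{eq:agmon}) follow by induction on $j$.
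\end{proof}

We also need to control the dynamics $\tau_t(O)=e^{itH_\sigma}Oe^{-itH_\sigma}$. Although $V_\sigma$ is large, we will see that information travels only a bounded number of interaction ranges in a time of order one. We first recall the basic step in the proof of Lieb-Robinson bounds. Let $\partial_tu_t=i\cD(t)u_t$ with $u_0=1$ and $\cD(t)$ self-adjoint, and let $\alpha_t(O)=u_t^*Ou_t$. If $\cD_O(t)$ is self-adjoint and $\cD(t)-\cD_O(t)$ commutes with $O$, then
\begin{equation}\label{eq:LRstep}
\|[\alpha_t(O),T]\|\le\|[O,T]\|+2\|O\|\int_0^tdt'\,\|[\alpha_{t'}(\cD_O(t')),T]\|\,.
\end{equation}
Indeed, the derivative of $X=[\alpha_t(O),T]$ is $-i[\alpha_t(\cD_O),X]+i[\alpha_t(O),[\alpha_t(\cD_O),T]]$, and the first of these terms preserves the norm.

\begin{lemma}\label{lm:LR}
Let $0\le\sigma\le\sigma_*$ and $r=r(\sigma)$. For $\ell\ge r$, $\ell'\ge0$ and $O\in\cA_{B(z,\ell)}$,
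\begin{equation}\label{eq:LR}
\tail_z(\tau_t(O),\ell+\ell')\le C\|O\|\,\ell^d\,e^{Ct^2-\ell'/r}\,.
\end{equation}
\end{lemma}

\begin{proof}
We have $V_\sigma=\sum_{x,y}v(x-y)(n_x-\nu)(n_y-\nu)$, with $v=\lambda\int_1^rdr'\,r'^{-1-s}g(\cdot/r')$. Set $J_{bb'}=2\sum_{x,y}m_b(x)v(x-y)m_{b'}(y)$. Because $m_b$ and $m_{b'}$ have sum zero, $J_{bb'}$ is controlled by the second derivatives of $v$. Therefore
\begin{equation}\label{eq:J}
\sum_{b'}|J_{bb'}|\le C\int_1^r\frac{dr'}{r'^{\,1+s}}\,r'^{\,d-2}\le C\,,
\end{equation}
where we used $s>d-2$. Also, $J_{bb'}=0$ if $\dist(x_b,x_{b'})>Cr$.

Write $O(t)=e^{itV_\sigma}Oe^{-itV_\sigma}$. Since the terms of $V_\sigma$ commute, this enlarges supports by at most $2r$, for all $t$. By (\ref{eq:kb}), $k_b(t)=e^{itG_b(n)}k_b$, where $G_b(n)=V_\sigma(n)-V_\sigma(n-m_b)$ is affine in $n$ and $G_b(n-m_{b'})=G_b(n)-J_{bb'}$. If the supports of $k_b$ and $k_{b'}$ are disjoint, it follows that
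\begin{equation}\label{eq:weyl}
k_b(t)\,k_{b'}(t')=e^{i(t-t')J_{bb'}}\,k_{b'}(t')\,k_b(t)\,.
\end{equation}

Let $\alpha_t$ be generated as above by $\cD(t)=-\sum_bk_b(t)$, so that $\tau_t(O)=\alpha_t(O(t))$. Fix $t_*>0$ (negative times are treated in the same way) and an operator $T$ with $\|T\|\le1$, supported in $Y=\bT\setminus B(z,\ell+\ell')$. Define
\[ f_b(t)=\sup_{0\le t'\le t_*}\|[\alpha_t(k_b(t')),T]\|\,. \]
We have $\partial_t\alpha_t(k_b(t'))=i\sum_{b'}\alpha_t([k_{b'}(t),k_b(t')])$. For disjoint supports, (\ref{eq:weyl}) shows that this commutator equals the product of the two operators times a number of modulus at most $t_*|J_{bb'}|$. The Leibniz rule then gives, for $0\le t\le t_*$,
\[ f_b(t)\le f_b(0)+C\int_0^tdt'\sum_{b'}M_{bb'}\big(f_b(t')+f_{b'}(t')\big)\,, \]
with $M_{bb'}=\mathbf 1(\dist(x_b,x_{b'})\le2\ell_0)+t_*|J_{bb'}|$. This kernel has range $Cr$, and its row sums are at most $C(1+t_*)$ by (\ref{eq:J}). Furthermore, $f_b(0)=0$ if $\dist(x_b,Y)>Cr$. Gronwall's lemma for $\sup_be^{\dist(x_b,Y)/r}f_b(t)$ yields
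\[ f_b(t)\le C\,e^{Ct_*^2-\dist(x_b,Y)/r}\,. \]
Finally, we apply (\ref{eq:LRstep}) to $O(t_*)$. We take for $-\cD_O(t)$ the sum of the $k_b(t)$ with $x_b\in B(z,\ell+Cr)$. There are at most $C\ell^d$ of them, and (\ref{eq:LR}) follows.
\end{proof}

Let $w\ge0$ be an even Schwartz function with $w(0)>0$, $\int w=1$ and $\hat w$ supported in $(-\gamma/2,\gamma/2)$. Let $w_1(t)=\mathrm{sgn}(t)\int_{|t|}^\infty w$. As in \cite{HW,BMNS}, we introduce
\[ \cF(O)=\int dt\,w(t)\,\tau_t(O),\qquad\cI(O)=\int dt\,w_1(t)\,\tau_t(O)\,. \]
If $\sigma$ is regular, integration by parts and (R1) give
\begin{equation}\label{eq:filter}
i[H_\sigma,\cI(O)]=\cF(O)-O,\qquad[\cF(O),P_\sigma]=0\,.
\end{equation}
If $O$ is localized at $(z,r(\sigma))$ with size $a$, then $\cF(O)$ and $\cI(O)$ are localized at $(z,r(\sigma))$ with size $r(\sigma)^da$. To see this for the tail at distance $\ell\ge2r$, replace $O$ by $\bE_{z,\ell/2}O$, use (\ref{eq:LR}) for $|t|\le(\ell/r)^{1/3}$, and use the decay of $w$ and $w_1$ for larger $|t|$.

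The central step in the proof is the following proposition, which takes care of all scales up to $R$. We abbreviate the index $\sigma_*$ by $*$.

\begin{proposition}\label{prop:flow}
Under the assumptions of Theorem \ref{thm:gen}, let $\eps$ be small and $L$ large enough. Then $\sigma_*$ is regular. The $D$ lowest eigenvalues of $H_*$ lie in an interval of length $\OL$, and they are separated from the others by at least $3\gamma/4$. Moreover, there is a unitary $\cU\in\cA_\bT$ with $\cU^*P_*\cU=Q$ such that
\begin{equation}\label{eq:Uloc}
\tail_z(\cU^*O\,\cU,2\ell)\le C_p\|O\|\,(R^{1+\delta}/\ell)^p
\end{equation}
for all $p\in\bN$, $\ell\ge R^{1+\delta}$ and $O\in\cA_{B(z,\ell)}$.
\end{proposition}

Proposition \ref{prop:flow} is proved in Section \ref{sec:flow}. We first use it to complete the proof of the theorem, by adding the scales larger than $R$.

\begin{proof}[Proof of Theorem \ref{thm:gen}]
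Let $f$ be $\cos k\cdot x$ or $\sin k\cdot x$. Then $\cE(f)\le CL^d|k|^2$. By periodicity and neutrality, $\omega_*(\rho(f))=0$ if $|k|<1$. From (\ref{eq:mu}) and (\ref{eq:var}) we conclude that $W_\infty$ satisfies the assumptions of Lemma \ref{lm:comm} with
\[ \beta=CL^dR^{-s-2}=CL^{-c},\qquad c=\vartheta(s+2)-d>0\,. \]
Set $W=\lambda W_\infty$, so that $H=H_*+W$. Since $W\ge0$ and $\|P_*WP_*\|\le\beta$, the min-max principle gives
\begin{equation}\label{eq:minmax}
E_{D+1}\ge e_*+3\gamma/4,\qquad e_*\le E_1\le E_D\le e_*+\beta+\OL\,.
\end{equation}
This proves (\ref{eq:gap}). For the other two bounds we use perturbation theory to arbitrarily high order. We may assume that $\vartheta(1+\delta)<\kappa<1$, and we set $\ell_*=L^\kappa$.

Let $\cM$ be the class of ($L$-dependent) operators of the form
\[ \sum_\alpha c_\alpha\,O_{\alpha,1}\cdots O_{\alpha,m}+\OL\,, \]
where $m\le C$, $\sum_\alpha|c_\alpha|\le L^C$, and each factor is an observable of norm at most one in a ball of radius $C\ell_*$. The balls may be anywhere on the torus. The class $\cM$ is a $*$-algebra and contains $W$. By (\ref{eq:Uloc}), it is invariant under $O\mapsto\cU^*O\,\cU$. It is also invariant under the map $\cI$ associated with $H_*$. In fact, times $|t|>(\ell_*/R)^{1/3}$ contribute $\OL$; for smaller times we apply (\ref{eq:LR}) to each factor and approximate the integral by Riemann sums.

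We claim that
\begin{equation}\label{eq:scalar}
P_*OP_*=\omega_*(O)P_*+\OL\qquad\text{for all }O\in\cM\,.
\end{equation}
After conjugating with $\cU$, it is enough to show that $QO_1\cdots O_mQ$ is a multiple of $Q$, up to $\OL$. Whenever the doubles of two supporting balls intersect, we merge the two into a larger ball. After at most $m$ steps we reach a product $O_1'\cdots O_{m'}'$ with $O_i'\in\cA_{B(z_i,\ell_i)}$ and $\ell_*\le\ell_i\le C\ell_*$, where the balls $B(z_i,2\ell_i)$ are disjoint. The projection $Q_{B(z_1,2\ell_1)}$ commutes with $O_2',\dots,O_{m'}'$ and acts as the identity on the range of $Q$. By (A3), we can therefore replace $O_1'$ by a number. Repeating this argument proves (\ref{eq:scalar}).

Let $\cR=(H_*-e_*)^{-1}(1-P_*)$. We multiply the first identity in (\ref{eq:filter}) by $\cR$ on the left and by $P_*$ on the right. Since $(H_*-e_*)P_*=\OL$, we find with (\ref{eq:scalar}) that
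\begin{equation}\label{eq:RO}
\cR OP_*=-i\big[\cI(O)-\omega_*(\cI(O))\big]P_*+\OL\qquad\text{for all }O\in\cM\,.
\end{equation}

Now set $\Xi_0=P_*$ and define recursively, for $m\ge1$,
\[ \epsilon_m=\omega_*(W\Xi_{m-1}),\qquad\Xi_m=-\cR\Big(W\Xi_{m-1}-\sum_{i=1}^m\epsilon_i\,\Xi_{m-i}\Big)\,. \]
Let $S=(1+W_\infty/\beta)^{1/2}$. It follows from (\ref{eq:agmon}) that $\|S^j\cR u\|\le C_j\|S^ju\|$. We also have $\|S^jWu\|\le\beta\|S^{j+2}u\|$. By induction on $m$,
\begin{equation}\label{eq:order}
\|S^j\Xi_m\|\le C_{j,m}\,\beta^m,\qquad|\epsilon_m|\le C_m\,\beta^m\,.
\end{equation}
By (\ref{eq:RO}) and another induction, $\Xi_m=O_mP_*+\OL$ with $O_m\in\cM$. Using $P_*\Xi_m=0$ for $m\ge1$, and then (\ref{eq:scalar}), we obtain
\[ (H_*-e_*)\Xi_m+W\Xi_{m-1}-\sum_{i=1}^m\epsilon_i\,\Xi_{m-i}=P_*W\Xi_{m-1}-\epsilon_mP_*=\OL\,. \]
Fix $N\in\bN$, and put $\Xi=\sum_{m=0}^N\Xi_m$ and $E=e_*+\sum_{m=1}^N\epsilon_m$. We sum the last identity over $1\le m\le N$. The remaining terms are of order at least $N+1$, so (\ref{eq:order}) gives
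\begin{equation}\label{eq:quasi}
\|(H-E)\Xi\|\le C_N\beta^{N+1}\,.
\end{equation}
Since $P_*\Xi=P_*$, we have $\|\Xi u\|\ge\|u\|$ on the $D$-dimensional range of $P_*$. Hence $H$ has at least $D$ eigenvalues within distance $C_N\beta^{N+1}$ of $E$. For large $L$, these are $E_1,\dots,E_D$, by (\ref{eq:minmax}) and because $|E-e_*|\le C_N\beta$. As $N$ is arbitrary, (\ref{eq:split}) follows.

From (\ref{eq:quasi}) and (\ref{eq:minmax}) we also get $\|(1-\Pi)\Xi\|\le C_N\beta^{N+1}$. Thus $\Pi\Xi$ maps the range of $P_*$ onto the range of $\Pi$, with a uniformly bounded inverse. Let $O\in\cA_{B(z,\ell_*)}$ with $\|O\|\le1$. By (\ref{eq:scalar}), both $\Xi^*O\Xi$ and $\Xi^*\Xi\ge P_*$ are multiples of $P_*$ up to $\OL$. Hence there is a bounded number $a$ with $\Xi^*(O-a)\Xi=\OL$, and therefore $\|\Pi(O-a)\Pi\|\le C_N\beta^{N+1}$. Taking the normalized trace identifies $a$ up to the same error. This proves (\ref{eq:tqo}).
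\end{proof}

\section{Control of the Flow}\label{sec:flow}

In this section we prove Proposition \ref{prop:flow}. We construct unitaries $\cU_\sigma$ that map the range of $Q$ onto the range of $P_\sigma$, and we derive a differential inequality for $\cU_\sigma^*H_\sigma\cU_\sigma$. We write $r=r(\sigma)$ and $\xi=r^{1+\delta}$. For $\sigma\ne1$,
\[ \partial_\sigma H_\sigma=\eps\int_\bT\frac{dz}{r^d}\,W_z\,. \]
If $\sigma>1$, then $W_z=(\lambda/\eps)A_{r,z}^2$. If $\sigma<1$, we take for $\eps W_z$ the sum of those terms of $\Phi+\lambda V_{\rm sr}$ whose index $x$ lies in $z+[0,1)^d$.

For large $r$, the norm of $W_z$ is large, and the usual quasi-adiabatic generator built from $W_z$ is of no use. The next lemma, which is where we use $\lambda\ge0$, replaces $W_z$ by a small operator. The proofs of the three lemmas of this section are given at its end.

\begin{lemma}\label{lm:split}
For regular $\sigma$ there are self-adjoint operators $Y_z$, measurable in $z$ and piecewise continuous in $\sigma$, such that
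\begin{equation}\label{eq:WY}
W_z-Y_z\ge0,\qquad(W_z-Y_z)P_\sigma=0\,.
\end{equation}
Moreover, $\cF(Y_z)$ and $\cI(Y_z)$ are localized at $(z,\xi)$ with size $r^{-\eta/2}$.
\end{lemma}

Starting from the unitary $\cU_0$ of Theorem \ref{thm:gen}, we define $\cU_\sigma$ for regular $\sigma$ by
\begin{equation}\label{eq:flow}
\partial_\sigma\cU_\sigma=i\cD_\sigma\cU_\sigma,\qquad\cD_\sigma=\eps\int_\bT\frac{dz}{r^d}\,\cI(Y_z)\,.
\end{equation}

\begin{lemma}\label{lm:loc}
Let $\sigma=0$ or let $\sigma$ be regular. For $\ell\ge\xi$ and $O\in\cA_{B(z,\ell)}$,
\begin{equation}\label{eq:loc}
\tail_z(\cU_\sigma^*O\,\cU_\sigma,2\ell)\le C_p\|O\|\,(\xi/\ell)^p\,.
\end{equation}
Consequently, if $O$ is localized at $(z,\xi)$ with size $a$, then so is $\cU_\sigma^*O\,\cU_\sigma$.
\end{lemma}

The last ingredient is a relative bound of the kind used in \cite{BH,MZ}, in which we keep track of the length scale.

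\begin{lemma}\label{lm:rel}
Let $1\le\xi\le R^{1+\delta}$, and let $G=G^*$ be localized at $(z,\xi)$ with size $a\le1$. Then
\begin{equation}\label{eq:QGQ}
QGQ=\omega(G)Q+\OL\,.
\end{equation}
If in addition $[G,Q]=0$ and $\omega(G)=0$, then
\begin{equation}\label{eq:rel}
\pm G\le Ca\sum_{j\ge0}2^{-j(d+1)}\,\cH_{B(z,2^{j+1}\xi)}+\OL\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
At $\sigma=0$, (R1) and (R2) follow for large $L$ from (\ref{eq:hyp}) and (A2), and $\cU_0^*P_0\cU_0=Q$. Property (R3) follows from Lemma \ref{lm:loc} and (\ref{eq:QGQ}). Thus $0$ is regular.

Let $\sigma_1$ be regular, and consider $K_\sigma=\cU_\sigma^*H_\sigma\cU_\sigma$ for $\sigma\le\sigma_1$. By (\ref{eq:flow}) and (\ref{eq:filter}),
\begin{equation}\label{eq:dK}
\begin{split}
\partial_\sigma K_\sigma&=\cU_\sigma^*\big(\partial_\sigma H_\sigma+i[H_\sigma,\cD_\sigma]\big)\cU_\sigma\\
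&=\eps\int_\bT\frac{dz}{r^d}\,\cU_\sigma^*\big(W_z-Y_z+\cF(Y_z)\big)\cU_\sigma\,.
\end{split}
\end{equation}
By (\ref{eq:WY}) and (\ref{eq:filter}), this operator commutes with the spectral projection $\tilde P_\sigma=\cU_\sigma^*P_\sigma\cU_\sigma$ of $K_\sigma$. Differentiating $[K_\sigma,\tilde P_\sigma]=0$, we find $[K_\sigma,\partial_\sigma\tilde P_\sigma]=0$. The derivative of a projection is off-diagonal, so (R1) forces $\partial_\sigma\tilde P_\sigma=0$. Hence
\[ \cU_\sigma^*P_\sigma\cU_\sigma=Q\qquad\text{for all }\sigma\le\sigma_1\,. \]

Next, we define
\[ G_z=\cU_\sigma^*\cF(Y_z)\cU_\sigma-\omega\big(\cU_\sigma^*\cF(Y_z)\cU_\sigma\big)\,. \]
This operator commutes with $Q$ and satisfies $\omega(G_z)=0$. By Lemmas \ref{lm:split} and \ref{lm:loc}, it is localized at $(z,\xi)$ with size $r^{-\eta/2}$. Let $\tilde K_\sigma=K_\sigma-\omega(K_\sigma)$. From (\ref{eq:dK}) and (\ref{eq:WY}), we obtain
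\[ \partial_\sigma\tilde K_\sigma\ge\eps\int_\bT\frac{dz}{r^d}\,G_z,\qquad(\partial_\sigma\tilde K_\sigma)Q=\eps\int_\bT\frac{dz}{r^d}\,G_zQ\,. \]
We apply Lemma \ref{lm:rel}. Since $\int_\bT dz\,\cH_{B(z,\ell)}\le C\ell^d\,\cH$ and $(\xi/r)^d=r^{d\delta}\le r^{\eta/4}$, we get
\[ \partial_\sigma\tilde K_\sigma\ge-C\eps\,r^{-\eta/4}\,\cH-\OL,\qquad(\partial_\sigma\tilde K_\sigma)Q=\OL\,. \]
The function $r(\sigma)^{-\eta/4}$ is integrable on $[0,\infty)$. With the initial bounds (\ref{eq:hyp}), we conclude that
\begin{equation}\label{eq:K}
\tilde K_\sigma\ge(1-C\eps)\,\cH-\OL,\qquad\tilde K_\sigma Q=\OL
\end{equation}
for all $\sigma\le\sigma_1$, with constants that do not depend on $\sigma_1$.

Recall that $\cH\ge\gamma(1-Q)$. For $\eps$ small and $L$ large, (\ref{eq:K}) shows that the gap in (R1) is at least $3\gamma/4$, and that the length in (R2) is $\OL$. By Lemma \ref{lm:loc} and (\ref{eq:QGQ}), applied to $\cU_\sigma^*n_x\cU_\sigma$, the norm in (R3) is $\OL$ as well. So all three conditions hold strictly on $[0,\sigma_1]$. By continuity, the set of regular values is both open and closed in $[0,\sigma_*]$. Hence $\sigma_*$ is regular, and the proposition follows with $\cU=\cU_{\sigma_*}$.
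\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{lm:split}]
For $\sigma<1$ we have $r=1$, and we take $Y_z=W_z$. Let $\sigma>1$. Since $0\le\lambda/\eps\le1$, it is enough to treat $W=A^2$, with $A=A_{r,z}$.

We first show that $A$ is small on the range of $P_\sigma$. From $|\nabla\chi_{r,z}|\le Cr^{-1-s/2}$, we get
\[ \cE(\chi_{r,z})\le Cr^{d-2-s}=Cr^{-\eta}\,. \]
By the Poisson summation formula, $\sum_{y\in\bZ^d}\chi((x+y-z)/r)=r^d\hat\chi(0)+\mathcal O(r^{-p})$ for every $p$, uniformly in $x$ and $z$. The function $x\mapsto\omega_\sigma(n_x-\nu)$ is periodic and has mean zero. Hence the leading term cancels, and $|\omega_\sigma(A)|\le C_pr^{-p}$. Lemma \ref{lm:comm} now applies with $\beta=Cr^{-\eta}$ and gives
\[ \|W^jP_\sigma\|\le C_j\,r^{-j\eta}\qquad\text{for all }j\in\bN\,. \]
Let $a=r^{-\eta/2}$ and $Z=(W-a)_+$. Then $0\le Z\le a^{1-j}W^j$, and these operators commute. Therefore $\|ZP_\sigma\|\le C_jr^{-j\eta/2}$. In particular, we can fix a constant $C_1$ such that
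\[ \|ZP_\sigma\|^2\le\zeta:=C_1\,r^{-3d-3\eta}\,. \]

Next, we construct a localized cutoff that equals one on the range of $P_\sigma$ and on which $Z$ is small in norm. The operator $M=\cF(Z^2)$ is non-negative and commutes with $P_\sigma$, and $\|MP_\sigma\|\le\|P_\sigma Z^2P_\sigma\|\le\zeta$. Choose $\theta\in C_c^\infty(\bR;[0,1])$, equal to one on $[0,1]$ and to zero on $[2,\infty)$, and set $\Theta=\theta(M/\zeta)$. Then
\[ \Theta P_\sigma=P_\sigma,\qquad\Theta M\Theta\le2\zeta\,. \]
For a unit vector $u$, let $y(t)=\|\tau_t(Z)\Theta u\|$. The last inequality says that $\int w(t)y(t)^2dt\le2\zeta$. The operator $Z$ commutes with $V_\sigma$, has norm at most $Cr^{2d}$, and commutes with all but $Cr^d$ of the $k_b$. Thus $\|[H_\sigma,Z]\|\le Cr^{3d}$, and
\[ |y(t)-y(0)|\le Cr^{3d}|t|\,. \]
Choose $c_0>0$ with $w\ge c_0$ on $[0,c_0]$, and let $t_0=c_0r^{-3d-\eta}$. There is $t\in[0,t_0]$ with $y(t)^2\le C\zeta/t_0\le Cr^{-2\eta}$. It follows that $y(0)\le Cr^{-\eta}$, that is
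\[ \|Z\Theta\|\le Cr^{-\eta}\,. \]

We now define
\[ Y=W-(1-\Theta)Z(1-\Theta)=\min(W,a)+\Theta Z+Z\Theta-\Theta Z\Theta\,. \]
The first expression shows (\ref{eq:WY}), and the second shows $\|Y\|\le Cr^{-\eta/2}$. The construction is continuous in $\sigma$ and $z$.

To check the localization, observe that $W$ and $Z$ belong to $\cA_{B(z,r)}$. By the observation after (\ref{eq:filter}), $M$ is localized at $(z,r)$ with size $r^{5d}$. Writing $\theta$ as a Fourier integral, we see that $\|[\Theta,T]\|\le C\zeta^{-1}\|[M,T]\|$. Hence $\Theta$, $Y$, $\cF(Y)$ and $\cI(Y)$ are all localized at $(z,r)$ with size $r^K$, where $K$ depends only on $d$ and $\eta$. For $\ell\ge\xi$ and $p'\ge p$, the tails of $\cF(Y)$ and $\cI(Y)$ are thus bounded by
\[ C_{p'}\,r^K(r/\ell)^{p'}\le C_{p'}\,r^{K-\delta p'}(\xi/\ell)^p\,. \]
We choose $p'$ such that $K-\delta p'\le-\eta/2$. Since the norms of $\cF(Y)$ and $\cI(Y)$ are at most $C\|Y\|$, the lemma follows.
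\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:loc}]
We cut $[0,\sigma]$ at the integers and write $\cU_\sigma=u_J\cdots u_0\,u_{-1}$, where $u_{-1}=\cU_0$ and $u_j$ is the propagator of (\ref{eq:flow}) on $[j,j+1]\cap[0,\sigma]$. Set $\xi_{-1}=1$ and $\xi_j=r(j)^{1+\delta}$ for $j\ge0$. By Lemma \ref{lm:split} and because $d\delta\le\eta/2$, each $u_j$ is generated, over a time at most one, by an operator
\[ \int_\bT\frac{dy}{\xi_j^d}\,D_y\,, \]
with $D_y$ self-adjoint and localized at $(y,\xi_j)$ with size $1$. We claim that, for $O\in\cA_{B(z,\ell)}$ and $\ell'>0$,
\begin{equation}\label{eq:onestep}
\tail_z(u_j^*Ou_j,\ell+\ell')\le C_p\|O\|\,(1+\ell/\xi_j)^d\,(1+\ell'/\xi_j)^{-p}\,.
\end{equation}

To prove this, we measure lengths in units of $\xi_j$. Taking differences of the operators $\bE_{y,2^m}D_y$, we write $D_y=\sum_{m\ge0}D_{y,m}$, with self-adjoint $D_{y,m}\in\cA_{B(y,2^m)}$ and $\|D_{y,m}\|\le C_q2^{-mq}$ for every $q$. Fix $T$ with $\|T\|\le1$, supported in a set $Y$, and let $\alpha_t$ be the evolution. For a ball $X$ of radius $\ell_X$, let $f_X(t)$ be the supremum of $\|[\alpha_t(O),T]\|$ over $O\in\cA_X$ with $\|O\|\le1$. By (\ref{eq:LRstep}),
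\[ f_X(t)\le f_X(0)+C_q\int_0^tdt'\sum_{m\ge0}2^{-mq}\int_{B(y,2^m)\cap X\ne\emptyset}dy\,f_{B(y,2^m)}(t')\,. \]
The domain of the $y$-integral has volume at most $C2^{md}(1+\ell_X)^d$. On this domain,
\[ 1+\dist(X,Y)\le(1+2^{m+1})\big(1+\dist(B(y,2^m),Y)\big)\,. \]
With $q=p+2d+1$, it follows that
\[ F(t)=\sup_X\,f_X(t)\,(1+\ell_X)^{-d}\,(1+\dist(X,Y))^p \]
satisfies $F(t)\le2+C_p\int_0^tF(t')\,dt'$. Gronwall's lemma gives (\ref{eq:onestep}).

Now let $\ell\ge\xi$. The $\xi_j$ grow geometrically for $j\ge1$, and they are at most $\xi$. We can therefore choose $c_1>0$ such that the lengths $\ell_j=c_1(\xi_j\ell)^{1/2}$ satisfy $\sum_j\ell_j\le\ell$. We conjugate $O$ successively with $u_J,\dots,u_{-1}$. After the step $j$, we apply $\bE_{z,\cdot}$ with the current radius increased by $\ell_j$. The result belongs to $\cA_{B(z,2\ell)}$. By (\ref{eq:onestep}), it differs from $\cU_\sigma^*O\,\cU_\sigma$ by at most
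\[ C_p\|O\|\sum_j(\xi_j/\ell)^{p/2-d}\le C_p\|O\|\,(\xi/\ell)^{p/2-d} \]
for all $p>2d$. This proves (\ref{eq:loc}). The last statement of the lemma follows by applying (\ref{eq:loc}) to $\bE_{z,\ell}O$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:rel}]
Let $j_*$ be the largest integer with $2^{j_*}\xi\le L/8$. Since $\xi\le L^{\vartheta(1+\delta)}$, the number $2^{-j_*}$ is bounded by a constant times a negative power of $L$. For $0\le j\le j_*$, set
\[ G_j=\bE_{z,2^j\xi}\,G,\qquad Q_j=Q_{B(z,2^{j+1}\xi)}\,. \]
Then $\|G-G_j\|\le C_pa2^{-jp}$. Applying (A3) to $G_{j_*}$, we find
\[ \|QGQ-\omega(G)Q\|\le C_p\,a\,2^{-j_*p}\,, \]
which proves (\ref{eq:QGQ}).

Suppose now that $[G,Q]=0$ and $\omega(G)=0$. The last bound then implies $\|G_jQ\|\le C_pa2^{-jp}$ for all $j\le j_*$. Applying (A3) to $G_j^2$, we get
\[ \|G_jQ_j\|^2\le\omega(G_j^2)+C_p\,a^22^{-2jp}\le C_p\,a^22^{-2jp}\,. \]
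Hence $\tilde G_j=(1-Q_j)G_j(1-Q_j)$ satisfies $\|G-\tilde G_j\|\le C_pa2^{-jp}$. Put $\tilde G_{-1}=0$. Because $Q_j\le Q_{j-1}$, the self-adjoint operator $\tilde G_j-\tilde G_{j-1}$ vanishes on the range of $Q_j$. With (A2), this gives
\[ \pm(\tilde G_j-\tilde G_{j-1})\le C_p\,a\,2^{-jp}(1-Q_j)\le C_p\,\gamma^{-1}a\,2^{-jp}\,\cH_{B(z,2^{j+1}\xi)}\,. \]
We take $p=d+1$ and sum over $0\le j\le j_*$. Since $G-\tilde G_{j_*}=\OL$, we arrive at (\ref{eq:rel}).
\end{proof}

\end{document}
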